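# Multi-time distributions of the stochastic higher spin six vertex model and of ASEP

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borodin and Petrov computed joint $q$-moments of the height function of the inhomogeneous stochastic higher spin six vertex model at points of one row. Bufetov and Korotkikh extended this to points on a down-right path, and to the colored model. We remove the restriction on the points. We give a contour integral formula for the joint law of the height function at any finite set of points, with arbitrary left boundary data. We deduce the multi-time distribution of ASEP started from any configuration with a rightmost particle. We also compute all joint $q$-moments of the colored model.

## 1. Introduction

### 1.1 The model

We use the model of [BP], with its column parameters written as $\alpha_x=(\mathsf s_x\xi_x)^{-1}$ and $\beta_x=\mathsf s_x/\xi_x$. Suppose $g$ paths enter the vertex $(x,y)\in\mathbb Z_{\ge1}^2$ from below. Then one path exits to the right with probability

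$$\frac{(1-q^g)u_y}{u_y-\alpha_x}\ \text{ if no path enters from the left},\qquad \frac{u_y-q^g\beta_x}{u_y-\alpha_x}\ \text{ if one does}.\tag{1}$$

All other paths go up. We look at rows $1,\dots,N$. No path enters through the bottom boundary, and $\eta_y\in\{0,1\}$ paths enter row $y$ from the left. The *step* data of [BP] is $\eta\equiv1$.

Let $h(x,y)$ be the number of paths leaving column $x$ to the right in rows $1,\dots,y$. This is $\mathfrak h(x+1,y)$ in [BP].

We assume only that $q\neq0$ is not a root of unity, that $u_i\ne qu_j$ for all $i,j$, and that $u_i\ne\alpha_x$. Expectations are finite sums, so complex weights are allowed.

### 1.2 Previous results

Theorem 9.8 of [BP] computes $\mathbb E\prod_jq^{h(x_j,y)}$ for step data, with all points in one row. The strongest extension I know is [BK, Theorem 1.1], which builds on [BW]. It allows colors that increase along the left boundary, and points satisfying

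$$x_1\le\dots\le x_m,\qquad y_1\ge\dots\ge y_m.\tag{2}$$

The same condition appears in the Hall–Littlewood description of [BBW]. It excludes every pair of points with one strictly above and to the right of the other. Along such time-like directions, [OP] gives a coupling with a $q$-TASEP, but not a formula for the joint law.

Exact multi-time formulas are known for determinantal models, namely TASEP and last passage percolation [BL, JR, L]. For ASEP there are single-time formulas [TW, BCS, BP], and the multi-time scaling limit was identified by other methods [ACH]. I know of no earlier contour integral formula for the multi-time law of the height function of ASEP or of the vertex model.

### 1.3 Results

Put $\omega(z,w)=\dfrac{z-qw}{z-w}$ and $[n]!=\prod_{i=1}^n\frac{1-q^i}{1-q}$. When $\omega$, or a function of one variable, is applied to sets of variables, we mean the product over their elements. The *shuffle product* of symmetric functions is

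$$(A*B)(S)=\sum_{S=S_1\sqcup S_2}A(S_1)B(S_2)\,\omega(S_1,S_2).$$

Define

$$G_y(z)=\prod_{i=1}^y\omega(z,u_i),\qquad \lambda_x(z)=\frac{z-\beta_x}{z-\alpha_x},\qquad \Phi_{x,y}=\lambda_1\cdots\lambda_x\,G_y .$$

For $|z|=|w|$, the Izergin–Korepin determinant is

$$K(z|w)=\frac{\prod_{i,j}(z_i-qw_j)}{\prod_{i<j}(z_i-z_j)(w_j-w_i)}\det\Big[\frac1{(z_i-w_j)(z_i-qw_j)}\Big],\qquad K(\emptyset|\emptyset)=1.$$

For $|a|=r$, $|b|=s$ and $|z|=r+s$, put

$$\mathcal K(a,b|z)=(-1)^sq^{-rs-s(s+1)/2}\,\omega(b,z)\,K(z\,|\,a\cup q^{-1}b).$$

Let $Z_y(\eta)=q^{\eta_1+\dots+\eta_y}$, $\Delta_y=Z_y-Z_{y-1}$ and $e^*_y(z)=1/\big((z-qu_y)G_{y-1}(z)\big)$. The boundary data enter through the following functions of $k$ variables:

$$\Psi_\eta=\sum_{1\le i_1<\dots<i_k\le N}\Delta_{i_1}(\eta)\cdots\Delta_{i_k}(\eta)\;e^*_{i_k}*\dots*e^*_{i_1},\qquad \Psi_{\rm step}(w)=\frac{(-1)^kq^{k(k-1)/2}}{w_1\cdots w_k}.$$

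For a function $\phi$ on $\{1,q,q^2,\dots\}$, let $\phi[q^r,\dots,q^{r+l}]$ be its divided difference at the indicated $l+1$ nodes.

Let $D$ be the union of the open discs of radius $2m\epsilon$ about the distinct values of the $u_i$. Take $\epsilon$ so small that the closed discs are disjoint, and that $\bar D$ avoids $q\bar D$ and the finitely many $\alpha_x$ involved. Let $\gamma_i$ be the union of the concentric, positively oriented circles of radius $i\epsilon$.

**Theorem 1.** *Let $(x_j,y_j)\in\mathbb Z_{\ge0}\times\{0,\dots,N\}$, $1\le j\le m$, be arbitrary points, labelled so that $x_1\le\dots\le x_m$. Let $\phi_1,\dots,\phi_m$ be arbitrary functions. Put $\Phi_j=\Phi_{x_j,y_j}$, $\Phi_0=1$ and $\Lambda_j=\Phi_j/\Phi_{j-1}$. Then*

$$\begin{aligned}\mathbb E\prod_{j=1}^m\phi_j\big(q^{h(x_j,y_j)}\big)={}&\sum\ \prod_{j=1}^m\frac{\phi_j[q^{r_j},\dots,q^{r_j+l_j}]}{[r_j]!\,[s_j]!}\oint\!\cdots\!\oint\Psi_\eta(w^1)\\&\times\prod_{j=1}^m\bigg[\mathcal K(a^j,b^j|w^{j+1})\prod_{i<i'}\frac{w^j_{i'}-w^j_i}{w^j_{i'}-qw^j_i}\prod_{i=1}^{k_j}\Lambda_j(w^j_i)\frac{dw^j_i}{2\pi\mathrm i}\bigg].\end{aligned}\tag{3}$$

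*The notation is as follows.*

- *The sum is over integers $r_j,l_j,s_j\ge0$. With $k_j=r_j+l_j+s_j$ and $k_{m+1}=0$, they satisfy $r_j+s_j=k_{j+1}$ and $k_1\le N$.*
- *The list $w^j=(a^j,c^j,b^j)$ consists of consecutive groups of sizes $r_j,l_j,s_j$.*
- *The groups $a^j$ and $c^j$ run over $\gamma_j$, and $b^j$ runs over $\gamma_{2m-j}$.*

*For step data, $\Psi_\eta$ may be replaced by $\Psi_{\rm step}$.*

Indicator functions $\phi_j$ give the joint law. The choice $\phi_j(Z)=Z$ gives the joint $q$-moments. In that case $l_j\le1$, so each integral has dimension at most $m(m+1)/2$, wherever the points are. Section 5 shows how the formula of [BP] is recovered.

Next consider ASEP with right jump rate $1$ and left jump rate $q\in(0,1)$. Initially the sites $X\ge0$ are empty, and site $-y$ holds $\eta_y\in\{0,1\}$ particles for $y\ge1$. Let $\mathsf h_t(X)$ be the number of particles at sites $\ge X$ at time $t$.

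**Theorem 2.** *Let $0<t_1\le\dots\le t_m$, let $X_j\in\mathbb Z$, and let the $\phi_j$ be bounded. Then $\mathbb E\prod_j\phi_j(q^{\mathsf h_{t_j}(X_j)})$ equals the right side of (3) with $u_i\equiv1$, $N=\infty$, $\epsilon$ sufficiently small, and*

$$\Phi_j(z)=\Big(\frac{z-1}{z-q}\Big)^{X_j}\exp\frac{(1-q)^2\,t_j\,z}{(z-1)(z-q)}.$$

*The series converges absolutely. For step data, $\Psi_\eta=\Psi_{\rm step}$.*

Theorem 3, stated in Section 7, gives the joint $q$-moments of the colored model at arbitrary points, with arbitrary colors and arbitrary left boundary coloring. It removes both (2) and the monotonicity of the boundary colors from the setting of [BK, Theorem 1.1].

We do not treat paths entering from below, fused rows ($u_i=qu_j$), or asymptotics of (3).

### 1.4 Method and credits

We encode observables of one column by elements of the Feigin–Odesskii shuffle algebra. Crossing a column then becomes multiplication by $\lambda_x$ (Lemma 7). This is a form of the Markov duality of [BCS, CP]. We derive it from a four-point relation as in [BG, BK].

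The new step is Proposition 10. It describes multiplication of an *arbitrary* observable by a function of the height. It rests on a Riemann–Hilbert type splitting with domain wall kernels, which is modelled on the projections of Drinfeld currents in [DKP, KP]. The nested contours in (3) resemble those of [L].

## 2. The kernel

The shuffle product is associative, and multiplication by $f(S)=\prod_{z\in S}f(z)$ is a homomorphism for it. Its apparent poles at $z_i=z_j$ cancel by symmetry. The *degree* of a function is its number of variables.

Let $\mathbf 1$ be the constant function of degree one. By [M, III.(1.4)],

$$\mathbf 1^{*n}=\sum_{\sigma\in S_n}\prod_{i<j}\omega(z_{\sigma(i)},z_{\sigma(j)})=[n]!.\tag{4}$$

Direct computation gives $z*\mathbf 1=z_1+z_2$ and $\mathbf 1*z=q(z_1+z_2)$. Together with (4), this yields

$$\mathbf 1*(z-qu)=q\,(z-u)*\mathbf 1,\qquad (z-u)*(z-qu')=(z-u')*(z-qu).\tag{5}$$

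Write $\Omega(S)=\prod\omega(z,z')$, the product over ordered pairs of distinct elements of $S$.

**Lemma 4.** *We have*

$$K(\cdot|w)=\kappa_1*\dots*\kappa_k,\qquad \kappa_i(z)=\frac1{z-w_i}\prod_{j<i}\omega(z,w_j).\tag{6}$$

*In each of its variables, $K$ vanishes at infinity and has only simple poles, located at $z_i=w_j$. For $|p'|=|p|$, the iterated residue is*

$$\operatorname*{Res}_{p'=p}K(z\cup p'\,|\,w\cup p)=\Omega(p)\,\omega(p,w)\,\omega(z,p)\,K(z|w).\tag{7}$$

*Moreover,*

$$\mathcal K(a,b|z)=\sum_{z=a'\sqcup b'}\omega(b',a')\,K(a'|a)\,K(b|b').\tag{8}$$

*Proof.* Swapping $w_i$ and $w_{i+1}$ affects only $\kappa_i*\kappa_{i+1}$, which is unchanged by (5). So the shuffle product in (6) is symmetric in $w$. Only $\kappa_k$ depends on $w_k$. This gives the stated poles and decay for the shuffle product, and also (7) with $|p|=1$. The general case of (7) follows by iteration.

The determinant has the same symmetry, poles, decay and residue recursion. Induction on $k$ and Liouville's theorem prove (6).

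The determinant formula gives

$$K(b|b')=(-1)^sq^{-s(s+1)/2}\,\omega(b,b')\,K(b'|q^{-1}b).\tag{9}$$

By (6),
$$K(\cdot|q^{-1}b\cup a)=K(\cdot|q^{-1}b)*\big[\omega(\cdot,q^{-1}b)K(\cdot|a)\big].$$
Multiply this by $\omega(b,\cdot)$, and use (9) and $\omega(b,a')\,\omega(a',q^{-1}b)=q^{rs}$. This gives (8). ∎

## 3. Observables as symmetric functions

With the contours fixed, both sides of (3) are continuous in the $u_i$. So **we assume from now on that the $u_i$ are distinct** and lie inside $\gamma_1$. A *contour* is a union of circles in $D$, concentric with its discs and enclosing all the $u_i$.

Let $\mathcal A_k$ be the space of symmetric meromorphic functions $F$ on $D^k$ such that $F\prod_{i,y}(z_i-u_y)$ is holomorphic. Then $\mathcal A=\prod_k\mathcal A_k$ is an algebra under $*$. Let $\mathcal A_{\le y}$ and $\mathcal A_{>y}$ be the subalgebras of functions with poles only at the $u_i$ with $i\le y$, respectively $i>y$. Since $G_y$ has no zeros in $D$, we have $\mathcal A=G_y\mathcal A_{>y}$.

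For $L\subset\{1,\dots,N\}$ write $u_L=\{u_i:i\in L\}$, and put

$$\widehat F(L)=\frac{\operatorname{Res}_{z=u_L}F}{\Omega(u_L)},\qquad d\mu(z)=\frac1{k!\,\Omega(z)}\prod_{i=1}^k\frac{dz_i}{2\pi\mathrm i},\qquad\langle\Psi,F\rangle=\sum_{k=0}^N\oint\Psi F\,d\mu .$$

Here $\Psi$ and $F$ are multiplied degree by degree. The function $1/\Omega$ is holomorphic on $D^k$ and vanishes when two variables coincide. Hence $\langle\Psi,F\rangle=\sum_L\widehat{\Psi F}(L)$ whenever $\Psi F\in\mathcal A$.

Let $\mathcal N=\{F:\widehat F\equiv0\}$. This is a two-sided ideal for $*$, and it is stable under multiplication by holomorphic functions.

Put $K_L=K(\cdot|u_L)$. By (7), $\widehat{K_L}(L')=\delta_{L,L'}$. Also put

$$e_y=G_y-G_{y-1}=\frac{(1-q)u_y}{z-u_y}\,G_{y-1},\qquad F_Y=e_{i_1}*\dots*e_{i_k}\quad\text{for }Y=\{i_1<\dots<i_k\}.$$

**Lemma 5.** *For an integer interval $I=(y,y']$, the families $\{F_Y\}_{Y\subset I}$ and $\{G_yK_L\}_{L\subset I}$ have the same span. The $F_Y$ with $Y\subset(0,y]$ form a basis of $\mathcal A_{\le y}$ modulo $\mathcal N$.*

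*Proof.* Swap $u_i$ and $u_{i+1}$, where $i,i+1\in I$. This fixes $e_j$ for $j\neq i,i+1$, and by (5) it fixes $e_i*e_{i+1}$. It also fixes
$$\operatorname{span}(e_i,e_{i+1})=G_{i-1}\operatorname{span}\Big(\frac1{z-u_i},\frac1{z-u_{i+1}}\Big).$$
So the span of the $F_Y$ is invariant under permutations of $u_I$. Listing $u_L$ first and using (6), we see that this span contains $G_yK_L$. These $2^{|I|}$ functions are independent, which proves the first claim.

The second claim follows because the $K_L$ with $L\subset(0,y]$ form a basis of $\mathcal A_{\le y}$ modulo $\mathcal N$. ∎

We can therefore define a linear map $\operatorname{ev}$ from $\mathcal A$ to functions on $\{0,1\}^N$ by

$$\operatorname{ev}\mathcal N=0,\qquad\operatorname{ev}F_Y=\prod_{y\in Y}\Delta_y .$$

Lemma 5 gives

$$\operatorname{ev}(A*B)=\operatorname{ev}A\cdot\operatorname{ev}B\qquad\text{for }A\in\mathcal A_{\le y},\ \ B\in\operatorname{span}\{F_Y:Y\subset(y,N]\}.\tag{10}$$

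**Lemma 6.** *If $A\in\mathcal A_{\le y}$ has degree $r$, then $\operatorname{ev}(A*G_y)=(Z_y-q^r)\operatorname{ev}A$.*

*Proof.* We use induction on $y$. For $y=0$ both sides vanish. By Lemma 5, two cases suffice for the induction step.

If $A\in\mathcal A_{\le y-1}$, write $G_y=G_{y-1}+e_y$ and apply the induction hypothesis and (10).

Suppose instead that $A=A'*e_y$ with $A'\in\mathcal A_{\le y-1}$. The first identity in (5) gives $e_y*G_y=q\,G_{y-1}*e_y$. Also $\Delta_yZ_y=qZ_{y-1}\Delta_y$, because $\eta_y\in\{0,1\}$. Therefore

$$\operatorname{ev}(A*G_y)=q\,(Z_{y-1}-q^{r-1})\operatorname{ev}A'\cdot\Delta_y=(Z_y-q^r)\operatorname{ev}A.\qquad∎$$

**Lemma 7.** *Let $\eta$ and $\eta'$ be the occupations of the horizontal edges entering and leaving column $x$. For $F\in\mathcal A$,*
$$\mathbb E[\operatorname{ev}F(\eta')\mid\eta]=\operatorname{ev}(\lambda_xF)(\eta).$$

*Proof.* Write $\lambda=\lambda_x$, and let primes denote evaluation at $\eta'$. The number $g$ of paths entering $(x,y)$ from below satisfies $q^g=Z_{y-1}/Z'_{y-1}$. Put $\rho=(q-1)u_y/(u_y-\alpha_x)$. Checking the two cases in (1) gives

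$$\mathbb E[\Delta'_y\mid\eta,\eta'_1,\dots,\eta'_{y-1}]=\rho\,(Z'_{y-1}-Z_{y-1})+\lambda(u_y)\Delta_y.\tag{11}$$

Partial fractions give the matching identity

$$\lambda e_y=\rho\,(\lambda G_{y-1}-G_{y-1})+\lambda(u_y)e_y.\tag{12}$$

We prove the lemma for $F\in\mathcal A_{\le y}$ by induction on $y$. Both sides vanish on $\mathcal N$, and the case $y=0$ is trivial. For the step it suffices to take $F=A*e_y$, with $A\in\mathcal A_{\le y-1}$ of degree $r$.

Multiply (11) by $\operatorname{ev}A(\eta')$, and write $Z'_{y-1}-Z_{y-1}=(Z'_{y-1}-q^r)-(Z_{y-1}-q^r)$. By Lemma 6, (10) and the induction hypothesis, the expectation given $\eta$ is

$$\rho\operatorname{ev}(\lambda A*\lambda G_{y-1})-\rho\operatorname{ev}(\lambda A*G_{y-1})+\lambda(u_y)\operatorname{ev}(\lambda A*e_y).$$

Here $\lambda A*B$ means $(\lambda A)*B$. By (12), this equals $\operatorname{ev}(\lambda A*\lambda e_y)=\operatorname{ev}(\lambda F)$. ∎

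The next lemma is a version of the spatial orthogonality in [TW, BP].

**Lemma 8.** *For $F\in\mathcal A$ we have $\operatorname{ev}F(\eta)=\langle\Psi_\eta,F\rangle$. For $\eta\equiv1$ this also equals $\langle\Psi_{\rm step},F\rangle$.*

*Proof.* The functions $\Psi$ are holomorphic on $D^k$, so all three expressions vanish on $\mathcal N$. Put $F_Y^*=e^*_{i_k}*\dots*e^*_{i_1}$. For the first claim it suffices to show $\langle F^*_{Y'},F_Y\rangle=\delta_{Y,Y'}$.

Let $y=\min(Y\cup Y')$, and set
$$A=G_yF^*_{Y'\setminus y},\qquad B=F_{Y\setminus y}/G_y,\qquad f=\frac{e_y}{G_y}=\frac{(1-q)u_y}{z-qu_y},\qquad f^*=G_ye_y^*=\frac1{z-u_y}.$$
Then $A$ and $f$ are holomorphic, and $f(u_y)=1$. By Lemma 5, $B$ is a combination of the $K_L$ with $L\subset(y,N]$. There are three cases.

*Case $y\in Y\setminus Y'$.* The pairing is $\langle A,f*B\rangle$. It vanishes because $f\in\mathcal N$.

*Case $y\in Y\cap Y'$.* The pairing is $\langle A*f^*,f*B\rangle$. Only residues at sets $u_L\cup\{u_y\}$ contribute, and only from the terms in which both $f$ and $f^*$ receive the variable at $u_y$. The factors $\omega(u_L,u_y)\,\omega(u_y,u_L)$ cancel against $\Omega$. What remains is $\langle A,B\rangle=\langle F^*_{Y'\setminus y},F_{Y\setminus y}\rangle$, and we conclude by induction.

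*Case $y\in Y'\setminus Y$.* We show $\langle A*f^*,K_L\rangle=0$. The residue at $u_L$ contributes
$$\sum_{i\in L}\frac{A(u_{L\setminus i})\,\omega(u_{L\setminus i},u_i)}{u_i-u_y}.$$
By (7), the residue at $u_{L\setminus i}\cup\{u_y\}$ contributes $A(u_{L\setminus i})\,\omega(u_{L\setminus i},u_i)/(u_y-u_i)$. The terms cancel in pairs.

For the second claim, note that $G_y(0)=q^y$. By (4), the identity $\operatorname{ev}F(1,\dots,1)=F(0,\dots,0)/[k]!$ holds for each $F_Y$ of degree $k$. By Lemma 5 it holds for each $K_L$. By (6) and (4),
$$K_L(0,\dots,0)/[k]!=\prod_i\kappa_i(0)=\Psi_{\rm step}(u_L)=\langle\Psi_{\rm step},K_L\rangle.\qquad∎$$

## 4. Multiplication by a function of the height

For $F\in\mathcal A_k$ and $|a|+|b|=k$, define

$$F(a|b)=\oint\mathcal K(a,b|z)\,F(z)\,d\mu(z),\tag{13}$$

where the contour has $a$ inside and $b$ outside. By (8),

$$F(a|b)=\oint\!\!\oint\frac{K(a'|a)\,K(b|b')}{\omega(a',b')}\,F(a'\cup b')\,d\mu(a')\,d\mu(b').\tag{14}$$

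In (14) the two contours can be moved independently. This continues $F(a|b)$ to all $a\subset D$ and $b\subset D\setminus\{u_i\}$. Evaluating the $b'$ integral by residues gives

$$F(a|b)=\sum_{|L|=|b|}A_L(a)\,K_L(b),\tag{15}$$

where each $A_L$ is symmetric and holomorphic on $D^{|a|}$. If $F\in\mathcal A_{>y}$, only sets $L\subset(y,N]$ occur.

**Lemma 9 (splitting).** *We have $F(w)=\sum_{w=a\sqcup b}\omega(a,b)\,F(a|b)$. Equivalently, $F=\sum_LA_L*K_L$.*

*Proof.* We first show that

$$\Sigma(w|z):=\sum_{w=a\sqcup b}\omega(a,b)\,\mathcal K(a,b|z)=0\qquad\text{for }|w|=|z|\ge1.\tag{16}$$

This is a degenerate case of Korepin's sum formula [K], but here is a direct proof. In degree one it reads $\frac1{z-w}+\frac1{w-z}=0$.

In general, $\Sigma$ is rational in $w_1$ and vanishes at infinity. It has no pole at $w_1=w_j$, by symmetry. Expand it using (8). A pole at $w_1=z_j$ comes from the terms with $w_1\in a$ and $z_j\in a'$, and from those with $w_1\in b$ and $z_j\in b'$. Put $w'=w\setminus w_1$ and $z'=z\setminus z_j$. By (7), the residue is

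$$\big[\omega(z_j,z')\,\omega(w',z_j)-\omega(z_j,w')\,\omega(z',z_j)\big]\,\Sigma(w'|z').$$

This vanishes by induction, and (16) follows from Liouville's theorem.

Now fix distinct points $w$ on a contour. In (14), integrate $a'$ over a larger contour and $b'$ over a smaller one. Move the variables $a'$ to the smaller contour, one at a time. We cross only poles at points of $a$. Each such point is used at most once, because of the factor $1/\Omega$.

By (7), taking residues at a subset $p\subset a$ contributes

$$\omega(p,a\setminus p)\oint\mathcal K(a\setminus p,b|z)\,\frac{F(p\cup z)}{\omega(p,z)}\,d\mu(z),$$

with $z$ on the smaller contour. Summing over $a$, $b$ and $p$ gives

$$\sum_{w=a\sqcup b}\omega(a,b)F(a|b)=\sum_{p\subset w}\omega(p,w\setminus p)\oint\Sigma(w\setminus p\,|\,z)\,\frac{F(p\cup z)}{\omega(p,z)}\,d\mu(z).$$

By (16), only $p=w$ survives, and that term is $F(w)$. The identity extends to all $w$ by analytic continuation. ∎

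Define a linear operator on $\mathcal A$ by

$$(\mathcal M_\phi F)(w)=\sum_{w=a\sqcup c\sqcup b}\phi[q^{r},\dots,q^{r+l}]\,[l]!\;\omega(a,c)\,\omega(a,b)\,\omega(c,b)\,F(a|b),\tag{17}$$

where $r=|a|$ and $l=|c|$. The operator does not depend on $y$.

**Proposition 10.** *If $F\in\mathcal A_{>y}$, then $\mathcal M_\phi F\in\mathcal A_{>y}$ and*
$$\operatorname{ev}(G_y\,\mathcal M_\phi F)=\phi(Z_y)\operatorname{ev}(G_yF).$$

*Proof.* We may assume that $F$ has degree $k$. Write $r=k-|L|$. By (4) and (15),

$$\mathcal M_\phi F=\sum_{L\subset(y,N]}\ \sum_{l\ge0}\phi[q^r,\dots,q^{r+l}]\;A_L*\mathbf 1^{*l}*K_L ,$$

which lies in $\mathcal A_{>y}$. Multiply by $G_y$, and note that $G_yA_L\in\mathcal A_{\le y}$. By Lemma 5, (10) and $l$ applications of Lemma 6,

$$\operatorname{ev}(G_y\mathcal M_\phi F)=\sum_L\bigg[\sum_{l\ge0}\phi[q^r,\dots,q^{r+l}]\prod_{i=0}^{l-1}(Z_y-q^{r+i})\bigg]\operatorname{ev}(G_yA_L)\operatorname{ev}(G_yK_L).$$

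By Lemma 5, $\operatorname{ev}(G_yA_L)$ is a combination of products of $r$ distinct $\Delta_i$ with $i\le y$. So the terms indexed by $L$ vanish unless $Z_y=q^n$ with $n\ge r$. In that case the bracket is a terminating Newton interpolation series, and it equals $\phi(Z_y)$.

Finally, $\sum_L\operatorname{ev}(G_yA_L)\operatorname{ev}(G_yK_L)=\operatorname{ev}(G_yF)$ by (10) and Lemma 9. ∎

## 5. Proof of Theorem 1

The occupations $\eta^x\in\{0,1\}^N$ of the edges leaving column $x$ form a Markov chain with $\eta^0=\eta$. Put $x_0=y_0=0$. Let $W_m=1$, of degree zero, and let $W_{j-1}=\Lambda_j\mathcal M_{\phi_j}W_j$. We claim that $W_j\in\mathcal A_{>y_j}$ and

$$\mathbb E\Big[\prod_{i>j}\phi_i\big(q^{h(x_i,y_i)}\big)\,\Big|\,\eta^{x_j}\Big]=\operatorname{ev}(G_{y_j}W_j)(\eta^{x_j}).$$

This is trivial for $j=m$. Assume it for $j$. Multiply by $\phi_j(Z_{y_j})$ and apply Proposition 10. Then condition on $\eta^{x_{j-1}}$ using Lemma 7. The result is $\operatorname{ev}$ of

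$$\lambda_{x_{j-1}+1}\cdots\lambda_{x_j}\,G_{y_j}\,\mathcal M_{\phi_j}W_j=G_{y_{j-1}}W_{j-1}.$$

The left side lies in $\mathcal A$, so $W_{j-1}\in\mathcal A_{>y_{j-1}}$. This proves the claim. Taking $j=0$ and applying Lemma 8 gives

$$\mathbb E\prod_j\phi_j\big(q^{h(x_j,y_j)}\big)=\big\langle\Psi_\eta,\ \Lambda_1\mathcal M_{\phi_1}\Lambda_2\mathcal M_{\phi_2}\cdots\Lambda_m\mathcal M_{\phi_m}1\big\rangle.\tag{18}$$

For step data, Lemma 8 lets us replace $\Psi_\eta$ by $\Psi_{\rm step}$.

It remains to write out (18). At stage $j$ we have an integral $\oint\Theta\cdot\mathcal M_{\phi_j}W_j\,d\mu$ over $\gamma_j$. Here $\Theta=\Lambda_1\Psi_\eta$ if $j=1$, and $\Theta=\Lambda_j\mathcal K(a^{j-1},b^{j-1}|\cdot)$ otherwise. In both cases $\Theta$ is symmetric. By (17), the terms with group sizes $r,l,s$ give

$$\phi_j[q^r,\dots,q^{r+l}]\;[l]!\oint\Theta\cdot W_j(a|b)\,\frac{d\mu(a)\,d\mu(c)\,d\mu(b)}{\omega(c,a)\,\omega(b,a)\,\omega(b,c)} .$$

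The integrand is regular when variables collide, so we may move $b$ to $\gamma_{2m-j}$. For $j<m$, the function $W_j(a|b)$ is then given by (13) with contour $\gamma_{j+1}$. This produces the integral of stage $j+1$.

By (4), against a symmetric integrand in $n$ variables, $d\mu$ may be replaced by
$$\frac1{[n]!}\prod_{i<i'}\omega(w_{i'},w_i)^{-1}\prod_i\frac{dw_i}{2\pi\mathrm i}.$$
Doing this in each group gives (3). ∎

**The known case.** Under (2), the functions $\Lambda_2,\dots,\Lambda_m$ are holomorphic in $D$. For holomorphic $F$, (15) gives $F(a|b)=0$ unless $b=\emptyset$, and Lemma 9 gives $F(a|\emptyset)=F(a)$. With $\phi_j(Z)=Z-q^{m-j}$ and step data, (18) collapses to

$$\mathbb E\prod_j\big(q^{h(x_j,y_j)}-q^{m-j}\big)=\langle\Psi_{\rm step},\Phi_m*\dots*\Phi_1\rangle.$$

For equal $y_j$, inverting the integration variables turns this into the identity of [BP, Lemma 9.11], from which their Theorem 9.8 is deduced.

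**The first new case.** Take $m=2$ and step data. Write $\Phi_2/\Phi_1=f_++f_-$, where $f_-$ is the sum of the principal parts in $D$. For any two points with $x_1\le x_2$,

$$\begin{aligned}\mathbb E\prod_{j=1}^2\big(q^{h(x_j,y_j)}-1\big)={}&(1-q)\oint\Phi_1(w)f_+(w)\frac{dw}{2\pi\mathrm iw}\\&+q\oint\!\!\oint\frac{w_2-w_1}{w_2-qw_1}\big(f_+(w_1)+f_-(w_2)\big)\prod_{i=1}^2\Phi_1(w_i)\frac{dw_i}{2\pi\mathrm iw_i}.\end{aligned}$$

Condition (2) forces $f_-=0$.

## 6. Proof of Theorem 2

**Finitely many particles.** Suppose $\eta$ has finite support. Take $u_i=1$, $\beta_x=\frac{1-\delta}{1-q\delta}$ and $\alpha_x=q\beta_x$. By (1), every edge carries at most one path. A lone horizontal path goes straight with probability $\delta$, and a lone vertical path goes straight with probability $q\delta$.

Regard a path leaving column $x$ in row $y$ as a particle at site $x-y$ at time $x$. Across one column, each maximal block of occupied rows moves up by one, with two exceptions of first order in $\delta$:

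- its lowest path stays in its row, with probability $\delta+O(\delta^2)$;
- its highest path moves up two rows, with probability $q\delta+O(\delta^2)$.

So the transition operator is $1+\delta\mathcal L+O(\delta^2)$ in the operator norm on bounded functions, where $\mathcal L$ is the bounded ASEP generator. With $n_j=\lfloor t_j/\delta\rfloor$, the vector $(h(n_j,n_j-X_j))_j$ therefore converges in law to $(\mathsf h_{t_j}(X_j))_j$ as $\delta\to0$.

Uniformly on the contours,

$$\lambda_x(z)\,\omega(z,1)=1+\delta\,\frac{(1-q)^2z}{(z-1)(z-q)}+O(\delta^2).$$

Hence $\Phi_{n_j,n_j-X_j}$ converges to the stated $\Phi_j$. For large $N$, the function $\Psi_\eta$ does not depend on $N$, and it vanishes in degrees above the number of particles. So (3) is a fixed finite sum, and we may pass to the limit.

**A bound uniform in $\eta$.** Consider a term of (3) with $k_1=k$. Below, $C$ denotes constants depending only on $q$ and $m$, and $V$ is the Vandermonde product. Take $\epsilon$ so small that $|z-1|\le|z-q|/2$ and $|z-qz'|\ge(1-q)/2$ for $z,z'\in D$.

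For $n\le k$, the definition of the shuffle product gives
$$|V\cdot(f_1*\dots*f_n)|\le C^{k^2}\prod_i\sup|f_i|.$$
We have $|e_y^*|\le C2^{-y}$ and $|\Delta_y|\le1$. So the series for $V\Psi_\eta$ converges uniformly on $D^k$, and $|V\Psi_\eta|\le C^{k^2}$.

By (6), (8) and (9), $\mathcal K(a,b|\cdot)$ is the shuffle product of the functions $\frac1{b_i-z}\prod_{i'>i}\omega(b_{i'},z)$, followed by the functions $\frac1{z-a_i}\prod_{i'<i}\omega(z,a_{i'})$. Distinct contours are at least $\epsilon$ apart, so

$$|V(w^{j+1})\,\mathcal K(a^j,b^j|w^{j+1})|\le C^{k^2}\epsilon^{-\binom{r_j+1}2-\binom{s_j+1}2}.$$

Symmetrize the product over $i<i'$ in (3) within each of the three groups, using (4). The result is bounded by

$$C^{k^2}\,|V(w^j)\,V(a^j)\,V(c^j)\,V(b^j)|\le C^{k^2}\,|V(w^j)|\;\epsilon^{\binom{r_j}2+\binom{l_j}2+\binom{s_j}2}.$$

The divided differences are at most $C^{k^2}\sup|\phi_j|$. Since $\sum_jl_j=k$, we have $\sum_jl_j^2\ge k^2/m$. The whole term is therefore at most

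$$M^k\,\big(C\epsilon^{1/(2m)}\big)^{k^2}\prod_j\sup|\phi_j|,$$

where $M$ may depend on $\epsilon$, $t_j$ and $X_j$, but not on $k$ or $\eta$. The number of terms with $k_1=k$ grows polynomially in $k$. For small $\epsilon$ the bound is summable.

**General $\eta$.** Let $\eta^{(n)}$ be $\eta$ truncated to $y\le n$. In the graphical construction of ASEP, there are almost surely bonds arbitrarily far to the left whose clocks do not ring before time $t_m$. So the heights at the given points, for $\eta^{(n)}$ and for $\eta$, agree for all large $n$. Dominated convergence on both sides proves the formula.

**Step data.** Apply Lemma 8 with $N=n$ and distinct $u_i$. It shows that $V\cdot(\Psi_{\eta^{(n)}}-\Psi_{\rm step})$ vanishes on $\{u_1,\dots,u_n\}^k$. So its contour integral against $\prod_i\prod_{y\le\nu_i}(w_i-u_y)^{-1}$ is zero whenever all $\nu_i\le n$.

Let $u_i\to1$, and then let $n\to\infty$. All Taylor coefficients of $V\cdot(\Psi_\eta-\Psi_{\rm step})$ at $(1,\dots,1)$ vanish, so $\Psi_\eta=\Psi_{\rm step}$. ∎

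## 7. The colored model

Paths now carry colors $1,\dots,n$, which are conserved at vertices. The left boundary is any $\eta\in\{0,\dots,n\}^N$, where $0$ means no path.

The weights of [BK, Section 1.2] are characterized as follows. For each $c$, the probability that a path of color $\ge c$ exits to the right is given by (1), counting only the incoming paths of color $\ge c$. Define $h^c$, $Z^c_y$ and $\Delta^c_y$ by counting paths of color $\ge c$.

### 7.1 Vector-valued symmetric functions

Let $H=\mathbb C^n$, with basis $\mathbf v_1,\dots,\mathbf v_n$. Define

$$T(\mathbf v_c\otimes\mathbf v_d)=\sum_{c',d'} T^{cd}_{d'c'}\,\mathbf v_{d'}\otimes\mathbf v_{c'}=\begin{cases}q\,\mathbf v_d\otimes\mathbf v_c,&c\ge d,\\ \mathbf v_d\otimes\mathbf v_c+(q-1)\,\mathbf v_c\otimes\mathbf v_d,&c<d.\end{cases}$$

This is the standard Hecke operator. It satisfies the braid relation and $(T-q)(T+1)=0$. Its Baxterization
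$$R(z,z')=1+\frac{T-q}{\omega(z',z)}$$
satisfies the Yang–Baxter equation, $R(z,z')R(z',z)=1$ and $R(z,z)=1$. It is holomorphic on $D^2$.

For a $k$-element set $S\subset D$, take one copy of $H^{\otimes k}$ for each ordering of $S$. Identify $v$ in the copy $(\dots,z',z,\dots)$ with $R(z,z')v$ in the copy $(\dots,z,z',\dots)$, where $R$ acts in these two positions. The identifications are consistent, and they define a space $H(S)$. Concatenation identifies $H(S)\otimes H(S')$ with $H(S\sqcup S')$.

A symmetric function is now a map $S\mapsto F(S)\in H(S)$ that is meromorphic in coordinates. The shuffle product is defined as before, with $A(S_1)\otimes B(S_2)$. Two properties carry over:

- Poles at $z_i=z_j$ cancel, because $R(z,z)=1$.
- No poles at $z_i=qz_j$ and no growth at infinity are created. Indeed, each $R(z,z')$ needed to reorder a term is multiplied by $\omega(z',z)$, and the product is $\omega(z',z)+T-q$.

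For scalar functions $f_i$, we regard $f_1*\dots*f_k$ as the linear map $v_1\otimes\dots\otimes v_k\mapsto f_1v_1*\dots*f_kv_k$. Then (5) becomes

$$\mathbf 1*(z-qu)=\big[(z-u)*\mathbf 1\big]\,T,\qquad(z-u)*(z-qu')=\big[(z-u')*(z-qu)\big]\,R(u,u').\tag{19}$$

On the $q$-eigenspace of $T$ this is (5). On the $(-1)$-eigenspace it follows from
$$f*g=\omega(z_1,z_2)\big(f(z_1)g(z_2)-f(z_2)g(z_1)\big),\qquad R(u,u')=\frac{u-qu'}{u'-qu}.$$

By (19), formula (6) defines a map $K(z|w):H(w)\to H(z)$ that does not depend on the ordering of $w$. Exactly as in Lemma 4, it has the stated poles and decay. It satisfies (7) with $K(z|w)\otimes1_{H(p)}$ on the right.

Apply the same construction to $H^*$ and the Hecke operator $PT^{\mathsf t}P$, where $P$ is the flip. Pairing oppositely ordered copies makes $H^*(S)$ dual to $H(S)$, and $H^*(S')\otimes H^*(S)$ dual to $H(S)\otimes H(S')$. Let $\widetilde K(z|w):H(z)\to H(w)$ be the transpose of the kernel for $H^*$. It has the same poles and decay. It satisfies (7) with $1_{H(p)}\otimes\widetilde K(z|w)$ on the right.

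### 7.2 The formula

Define $F(a|b)\in H(a)\otimes H(b)$ by (13), with

$$\mathcal K(a,b|z)=\sum_{z=a'\sqcup b'}\omega(b',a')\,\widetilde K(a'|a)\otimes K(b|b').$$

Define $\Psi_\eta$ as before, in the dual algebra, with each $\Delta_ye_y^*$ replaced by $\sum_c\Delta^c_y\,e^*_y\mathbf v_c^*$.

Let $\chi=\sum_c\mathbf v_c^*$, and let $T_i$ denote $T$ acting in positions $i,i+1$. On $H^{\otimes r}$ put
$$U^dv=(\chi\otimes1)\,T_1\cdots T_r\,(v\otimes\mathbf v_d).$$
By the braid relation, $U^d$ commutes with $T_1,\dots,T_{r-1}$, so it acts on $H(S)$. Let $\iota_d$ insert $\mathbf v_d$ between the factors of $H(a)\otimes H(b)$. Define

$$(\mathcal M^dF)(w)=\sum_{w=a\sqcup b}\omega(a,b)\,(U^d\otimes1)F(a|b)+\sum_{w=a\sqcup\{z\}\sqcup b}\omega(a,z)\,\omega(a,b)\,\omega(z,b)\;\iota_dF(a|b).$$

**Theorem 3.** *For arbitrary points labelled as in Theorem 1, arbitrary colors $d_j$, and arbitrary $\eta$,*

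$$\mathbb E\prod_{j=1}^mq^{h^{d_j}(x_j,y_j)}=\big\langle\Psi_\eta,\ \Lambda_1\mathcal M^{d_1}\Lambda_2\mathcal M^{d_2}\cdots\Lambda_m\mathcal M^{d_m}1\big\rangle .$$

*The right side is a finite sum of contour integrals of dimension at most $m(m+1)/2$.*

Points may be repeated, so these moments determine the joint law of all colored heights.

*Proof.* By continuity we again take the $u_i$ distinct. We check each step of Sections 3–5.

*Lemma 5.* By (19), swapping $u_i$ and $u_{i+1}$ preserves the image of $e_i*e_{i+1}$. Also $\widehat{K_L}(L')$ is the identity for $L'=L$ and zero otherwise. The same proof applies, with dimension $(n+1)^{|I|}$ in place of $2^{|I|}$. Define
$$\operatorname{ev}(e_{i_1}\mathbf v_{c_1}*\dots*e_{i_k}\mathbf v_{c_k})=\Delta^{c_1}_{i_1}\cdots\Delta^{c_k}_{i_k}.$$
Then (10) holds.

*Lemma 6.* The statement becomes

$$Z^d_y\operatorname{ev}A=\operatorname{ev}\big(A*G_y\mathbf v_d+U^dA\big),\qquad A\in\mathcal A_{\le y}.\tag{20}$$

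For $y=0$ it holds because $U^d=1$ in degree zero. The case $A\in\mathcal A_{\le y-1}$ is as before. For $A=A'*e_y\mathbf v_c$, we have the following three identities, summed over $c',d'$:

$$\begin{aligned}A*G_y\mathbf v_d&=\sum T^{cd}_{d'c'}\,A'*G_{y-1}\mathbf v_{d'}*e_y\mathbf v_{c'},\\ U^dA&=\sum T^{cd}_{d'c'}\,(U^{d'}A')*e_y\mathbf v_{c'},\\ \Delta^c_yZ^d_y&=\sum T^{cd}_{d'c'}\,Z^{d'}_{y-1}\Delta^{c'}_y .\end{aligned}$$

The first follows from (19), and the second from the definition of $U^d$. The third follows from $\Delta^c_y=(q-1)Z^c_{y-1}1_{\eta_y\ge c}$. Together with (10) and the induction hypothesis, they give (20).

*Lemma 7.* Relation (11) holds for each color. Use (20) in place of Lemma 6. The two extra terms $\pm\rho\operatorname{ev}(\lambda U^cA)$ cancel.

*Lemma 8.* Replace $f$ and $f^*$ by $fv$ and $f^*\xi$, with $v\in H$ and $\xi\in H^*$. The first case is unchanged, and the second gives $\xi(v)\langle A,B\rangle$. In the third case, pair with $K_Lv$, where now $v\in H(u_L)$. Both terms indexed by $i$ contain the same factor: $\xi\otimes A(u_{L\setminus i})$ applied to $v\in H(u_i)\otimes H(u_{L\setminus i})$. So they cancel as before.

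*Lemma 9.* In fixed coordinates, $\Sigma$ is rational in $w_1$, vanishes at infinity, and has poles only at the $z_j$. This follows from the two properties of the shuffle product in Section 7.1. Its residue at $z_j$ is a linear combination of $1\otimes\Sigma(w'|z')$ and $\Sigma(w'|z')\otimes1$, so (16) follows by induction. Moving the contours produces $1_{H(p)}\otimes\Sigma(w\setminus p|z)$ applied to $F(p\cup z)$, so again only $p=w$ survives. Hence
$$F=\sum_{L,v}A_{L,v}*K_Lv,$$
where $v$ runs over a basis of $H(u_L)$ and each $A_{L,v}$ is holomorphic.

*Conclusion.* By definition,
$$\mathcal M^dF=\sum_{L,v}\big(U^dA_{L,v}+A_{L,v}*\mathbf 1\mathbf v_d\big)*K_Lv.$$
For $F\in\mathcal A_{>y}$, (10) and (20) give $\operatorname{ev}(G_y\mathcal M^dF)=Z^d_y\operatorname{ev}(G_yF)$. The induction that proved (18) now proves the formula. Each $\mathcal M^d$ raises the degree by at most one, which gives the bound on the dimension. ∎
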